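\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thmI}{Theorem}
\newtheorem{corI}[thmI]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Oo}{\mathcal O}
\newcommand{\Dd}{\mathcal D}
\newcommand{\Ll}{\mathcal L}
\newcommand{\Hc}[1]{\mathcal H_\CC^{#1}}
\newcommand{\U}{\mathrm U}
\newcommand{\PU}{\mathrm{PU}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Theta Functions and the Failure of Superrigidity]{Theta Functions and the Failure of Superrigidity in Complex Hyperbolic Dimension Four}
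\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a cocompact arithmetic lattice in $\PU(4,1)$, defined over the fifth cyclotomic field, surjects onto the triangle group $(2,5,10)$. The homomorphism comes from a holomorphic map of a compact ball quotient onto the curve $y^2=x^5+1$, which we construct from the gradient of an odd theta function in genus ten.

It follows that this lattice is large, and that superrigidity fails for its finite index subgroups over every local field. Examples of this kind were previously known in $\PU(p,1)$ only for $p\leq3$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A lattice $\Gamma$ in a simple Lie group $G$ is \emph{superrigid} if every homomorphism $\Gamma\to\mathbf H(k)$ with unbounded and Zariski dense image extends continuously to $G$; here $\mathbf H$ is a connected adjoint simple group over a local field $k$. At the other extreme, $\Gamma$ is \emph{large} if a subgroup of finite index surjects onto a nonabelian free group. All lattices are superrigid in higher rank \cite{Mar91} and in quaternionic and octonionic hyperbolic geometry \cite{Cor92}, \cite{GS}, whereas $\mathrm{SO}(n,1)$ contains large lattices for every $n\geq2$ \cite{Lub}. The remaining groups are the isometry groups $\PU(p,1)$ of the complex hyperbolic spaces $\Hc p$, and Margulis asked when their arithmetic lattices are superrigid \cite[Problem~9]{Mar00}. What is known depends on the dimension.

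\medskip
\underline{$p\leq3$.} Livn\'e \cite{Liv} found lattices in $\PU(2,1)$ which surject onto cocompact Fuchsian groups (see \cite[\S~16]{DM}), and Mostow \cite{Mos} and Toledo \cite{Tol} found noninjective surjections between lattices in $\PU(2,1)$. These examples come from forgetful maps between Deligne--Mostow moduli spaces. Deraux \cite{Der} classified all such maps, and obtained in this way a compact quotient of $\Hc3$ which maps onto a hyperbolic curve.

\medskip
\underline{$p\geq4$.} Burger and Iozzi \cite[\S~1]{BI} singled out this range as the one in which the extent of superrigidity is unknown. Deraux's classification yields no map onto a curve here, and he points out that no other method is available. The known results are on the side of rigidity. They concern maximal representations (\cite{Cor88}, \cite{BI}, \cite{Poz}, \cite{KM}, \cite{CM}), representations of small dimension of certain arithmetic lattices \cite{Kli}, and representations satisfying a dynamical condition which arises from totally geodesic submanifolds \cite{BFMS}. To our knowledge, no lattice in this range has been shown to be large, or even not to be superrigid.

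\medskip
In this paper we show that both things happen for $p=4$. Let $\zeta=e^{2\pi i/5}$, $\Oo=\ZZ[\zeta]$ and $\eps=(1+\sqrt5)/2$. Let $L_p$ be the free $\Oo$-module with basis $e_0,\dots,e_p$ and Hermitian form
\begin{equation}\label{eq:form}
\la x,y\ra=-\eps x_0\bar y_0+x_1\bar y_1+\dots+x_p\bar y_p\,.
\end{equation}
The Galois conjugate of $\eps$ is negative, so the image $\Gamma_p$ of the unitary group $\U(L_p)$ in $\PU(p,1)$ is a cocompact arithmetic lattice.

\begin{thmI}\label{thm:main}
There is a surjective homomorphism $\rho$ from $\Gamma_4$ onto the triangle group
\[
\Delta(2,5,10)=\la a,b\mid a^2=b^5=(ab)^{10}=1\ra<\PU(1,1)\,.
\]
In particular a normal subgroup $\Gamma^0<\Gamma_4$ of index ten surjects onto the fundamental group of a closed surface of genus two, and $\Gamma_4$ is large.
\end{thmI}

Superrigidity then fails for all possible targets.

\begin{corI}\label{cor:super}
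Let $\mathbf H$ be a connected adjoint simple group over a local field $k$, with $\mathbf H(k)$ noncompact. Some finite index subgroup of $\Gamma_4$ has a homomorphism into $\mathbf H(k)$ with unbounded Zariski dense image and infinite kernel. This homomorphism does not extend to $\PU(4,1)$.
\end{corI}

The homomorphism $\rho$ has a geometric origin. We call a \emph{mirror} in $\Hc p$ any $\Gamma_p$-translate of the complex hyperplane $e_p^\perp$, and denote by $\Dd_p$ the union of all mirrors. Let $C_0$ be the smooth projective curve of genus two given by $y^2=x^5+1$.

\begin{thmI}\label{thm:map}
There is a surjective $\rho$-equivariant holomorphic map
\[
F:\Hc4\to\Hc1\,,
\]
and $\Dd_4$ is the preimage of the set of points whose stabilizer in $\Delta(2,5,10)$ has order ten. For every torsionfree subgroup $\Gamma<\Gamma^0$ of finite index, $F$ induces a surjective holomorphic map $\Gamma\backslash\Hc4\to C_0$.
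\end{thmI}

Such a map necessarily has critical points, by a theorem of Koziarz and Mok \cite{KMok}. Its translates under the commensurator have no critical direction in common, and this gives information in lower dimensions as well.

\begin{corI}\label{cor:product}
\begin{enumerate}
\item For some torsionfree subgroup $\Gamma<\Gamma_4$ of finite index and some $N$, the manifold $\Gamma\backslash\Hc4$ admits a holomorphic immersion into $C_0^N$.
\item For $p\leq4$, every arithmetic lattice in $\PU(p,1)$ defined by a Hermitian form over $\QQ(\zeta)$ is large. In particular $\PU(3,1)$ contains infinitely many commensurability classes of large cocompact lattices.
\end{enumerate}
\end{corI}

The proof of Theorems~\ref{thm:main} and~\ref{thm:map} uses no presentation of $\Gamma_4$ and no description of the quotient as a configuration space. It has two ingredients. Let $z_1,\dots,z_p$ be the ball coordinates on $\Hc p$ determined by (\ref{eq:form}).

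\begin{thmI}\label{thm:form}
There is a holomorphic one-form $\alpha$ on $\Hc4$ which transforms under $\Gamma_4$ by a character of finite order, and whose Taylor series at the origin begins with $d(z_1z_2z_3z_4)$.
\end{thmI}

That theta functions produce holomorphic one-forms on ball quotients is due to Kazhdan \cite{Kaz} and Shimura \cite{Shi}; see also \cite[Ch.~VIII]{BW}. What matters here is that $\alpha$ is an eigenform for the whole group $\Gamma_4$ and that its leading term is known. Restricting it to mirrors, we obtain the second ingredient.

\begin{thmI}\label{thm:div}
For $p=1,2,3$ there is a modular form of weight $4-p$ on $\Hc p$ whose divisor is exactly $\Dd_p$. If $\Gamma<\Gamma_4$ is torsionfree of finite index, the image of $\Dd_4$ in $\Gamma\backslash\Hc4$ is a divisor which is numerically trivial on each of its components.
\end{thmI}

The cohomology class of $\alpha$ and its Galois conjugates define a map to an abelian variety of dimension at least two, which contracts every mirror. By Theorem~\ref{thm:div} and the Hodge index theorem, the image of this map is a curve. This use of the index theorem is classical; compare \cite{Tot}. The triangle group is then identified by means of the Schwarz lemma.

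The argument depends on the weight $4-p$ reaching zero at $p=4$. It says nothing about $p\geq5$, where the existence of large lattices remains open.

\bigskip
\noindent
\emph{Application to Deformation Rigidity.} Let $\Gamma<\PU(p,1)$ be a cocompact lattice and $\tau:\Gamma\to G'$ a homomorphism into a group of Hermitian type with K\"ahler class $\kappa'$. Normalize all metrics to have minimal holomorphic sectional curvature $-1$, and let $\omega_p$ be the K\"ahler form of $\Hc p$. The Toledo invariant of $\tau$ is
\[
i_\tau=\int\tau^*\kappa'\wedge\omega_p^{p-1}\Big/\int\omega_p^p\,,
\]
computed on any finite manifold cover of $\Gamma\backslash\Hc p$. For $p\geq2$ and $G'=\PU(q,1)$ one has $|i_\tau|\leq1$, and in the case of equality $\tau$ can be deformed only by conjugation and inside a compact centralizer (\cite{GM}, \cite{Cor88}, \cite{BI}). In dimension four this rigidity does not persist for smaller nonzero values of the invariant.

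\begin{corI}\label{cor:toledo}
We have $0<i_\rho\leq1/4$. For every $G'$ of Hermitian type, composition with $\rho$ embeds $\Hom(\pi_1(C_0),G')$ into $\Hom(\Gamma^0,G')$ and multiplies Toledo invariants by $i_\rho$. In particular $\Gamma^0$ has a six-dimensional family of pairwise nonconjugate representations into $\PU(1,1)$ with discrete cocompact image and nonzero Toledo invariant.
\end{corI}

\bigskip
\noindent
\emph{Organization of the Paper:} Theorem~\ref{thm:form} is contained in Proposition~\ref{prop:form}, and Theorem~\ref{thm:div} consists of Propositions~\ref{prop:div} and~\ref{prop:trivial}. Theorems~\ref{thm:main} and~\ref{thm:map} are proven in \S~\ref{sec:proof}, and the three corollaries in \S~\ref{sec:cor}.

\section{Preliminaries on Hermitian Lattices and Theta Functions}

We fix notation and state the classical facts about theta functions on which the construction rests.

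\subsection{Mirrors and Modular Forms}
Let $\sigma$ be the automorphism $\zeta\mapsto\zeta^2$ of $\QQ(\zeta)$. It sends the unit $\eps$ to $-1/\eps$, so the $\sigma$-conjugate of the form (\ref{eq:form}) is positive definite. We identify $\Hc p$ with the set of negative lines in $L_p\otimes_\Oo\CC$. In the coordinates $z_i=x_i/(\sqrt\eps\,x_0)$ this is the unit ball.

The elements of $\Oo$ of modulus one form the group $\mu_{10}$ of tenth roots of unity. Hence $\det\gamma\in\mu_{10}$ for $\gamma\in\U(L_p)$, and $\Gamma_p=\U(L_p)/\mu_{10}$. The group $\U(L_p)$ contains the permutations of $e_1,\dots,e_p$. For $1\leq j\leq p$ it also contains the complex reflection $r_j$ which multiplies $e_j$ by $e^{2\pi i/10}$ and fixes the other basis vectors. We identify the mirror $M_p=\{z_p=0\}$ with $\Hc{p-1}$. Its stabilizer is $\U(L_{p-1})\times\la r_p\ra$.

\begin{lemma}\label{lem:mirrors}
The mirrors form a locally finite family, and two distinct mirrors which meet are orthogonal. Thus $\Dd_p$, taken with multiplicity one, is a divisor with normal crossings. For $p\geq2$,
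\begin{equation}\label{eq:incl}
(\Dd_p-M_p)|_{M_p}\geq\Dd_{p-1}\,.
\end{equation}
\end{lemma}

\begin{proof}
Distinct mirrors are the fixed sets of distinct elements of the discrete group $\Gamma_p$, which gives local finiteness. For orthogonality we argue as in \cite{ACT}. Let $e,e'\in L_p$ be independent vectors of norm one such that $e^\perp$ and $e'^\perp$ meet in $\Hc p$. They span a positive definite plane for both the form and its $\sigma$-conjugate. So all conjugates of the algebraic integer $\la e,e'\ra$ have modulus less than one, and $\la e,e'\ra=0$.

Finally, the $\U(L_{p-1})$-translates of $\{z_{p-1}=0\}$ are mirrors of $\Hc p$ other than $M_p$, and they cut out $\Dd_{p-1}$ on $M_p$.
\end{proof}

Let $\Ll$ be the tautological line bundle on $\Hc p$. The canonical bundle is $\Ll^{p+1}$, up to a twist by the determinant character. A \emph{modular form of weight $k$} is a holomorphic section of $\Ll^k$ which transforms under $\U(L_p)$ by a character of finite order. If $k>0$, the divisor of a nonzero such form descends to an ample divisor on any compact manifold quotient by a subgroup of $\Gamma_p$.

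We write sections of $\Ll^k$ as functions of $z$, using the trivialization $x_0=1$, which is invariant under the $r_j$. The normal bundle of $M_p$ is $\Hom(\Ll,\CC e_p)$. Therefore its conormal bundle is $\Ll$, equivariantly for $\U(L_{p-1})$.

\subsection{Theta Functions}\label{sec:theta}
Let $T/\Lambda$ be a principally polarized abelian variety. Thus $T$ carries a positive definite Hermitian form $H$ whose imaginary part $\Omega$ is integral and unimodular on $\Lambda$. A \emph{characteristic} is a function $s:\Lambda\to\{\pm1\}$ with
\[
s(\lambda+\mu)=(-1)^{\Omega(\lambda,\mu)}s(\lambda)s(\mu)\,.
\]
It determines, up to a scalar, a nonzero holomorphic function $\vartheta$ on $T$ such that
\[
\vartheta(u+\lambda)=s(\lambda)\,e^{\pi H(u,\lambda)+\frac\pi2H(\lambda,\lambda)}\,\vartheta(u)\qquad(\lambda\in\Lambda)\,.
\]
The divisors of these functions are the symmetric theta divisors \cite{BL}.

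We use the transformation law of $\vartheta$ in its representation theoretic form. Let $\varpi$ be the Weil representation of the metaplectic double cover of $\mathrm{Sp}(T,\Omega)$. For the first fact below see \cite[Ch.~4]{Fol}. For the second see \cite{Car}, \cite{Mum} and \cite[\S~8.6]{BL}.

\begin{enumerate}
\item[(W1)] The vectors of $\varpi$ which are finite under the preimage of $\U(T)$ form the module $\Sym(T)\otimes\det_T^{1/2}$. In the decomposition
\[
\mathfrak{sp}(T,\Omega)_\CC=\Sym^2T\oplus\mathfrak{gl}(T)\oplus\Sym^2T^*\,,
\]
the first summand acts by multiplication and the last by contraction, up to nonzero constants.
\item[(W2)] For $P\in\Sym(T)$, let $\partial_P$ be the corresponding differential operator with constant coefficients. Then $P\mapsto(\partial_P\vartheta)(0)$ extends to a continuous functional $\Theta$ on the smooth vectors of $\varpi$. If $\tilde\gamma$ lies over an element of $\mathrm{Sp}(T,\Omega)$ preserving $\Lambda$ and $s$, then $\Theta\circ\varpi(\tilde\gamma)=\kappa(\tilde\gamma)\Theta$ with $\kappa(\tilde\gamma)^8=1$.
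\end{enumerate}

Suppose that $\Lambda$ is an $\Oo$-module and that $\zeta$ preserves $\Omega$. The characteristics form an affine space over $\Hom(\Lambda,\ZZ/2)$, on which $\zeta-1$ is invertible. Hence \emph{exactly one characteristic is invariant under $\zeta$}. In dimension two its theta function behaves as follows.

\begin{lemma}\label{lem:surface}
Let $T/\Lambda$ be a principally polarized abelian surface with an automorphism $g$ of order five, and let $\vartheta$ be the theta function of the $g$-invariant characteristic. Then $T=T_1\oplus T_3$, where $g$ acts on $T_1$ by a primitive fifth root of unity $\eta$ and on $T_3$ by $\eta^2$. The restriction of $\vartheta$ to $T_k$ vanishes at the origin to order exactly $k$.
\end{lemma}

\begin{proof}
A polarized product of two elliptic curves has no automorphism of order five, and $C_0$ is the only curve of genus two which has one. So $T/\Lambda$ is the Jacobian of $C_0$, and $g$ is induced by $x\mapsto\eta x$ for some $\eta$ \cite[\S\S~11.7, 11.8]{BL}. The coordinates
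\[
w_1=\int\frac{dx}y\,,\qquad w_3=\int\frac{x\,dx}y
\]
on $T$ are multiplied by $\eta$ and $\eta^2$ respectively. Let $T_k$ be the $w_k$-axis.

The invariant symmetric theta divisor is the Abel--Jacobi image of $C_0$ based at $\infty$. With the local parameter $t=x^{-1/2}$, it is given near the origin by $w_1=-\frac23t^3+\cdots$ and $w_3=-2t+\cdots$. So $\vartheta$ is a unit times $w_1-\varphi(w_3)$, where $\varphi$ vanishes to order exactly three.
\end{proof}

\section{A Holomorphic One-Form}

In this section we construct $\alpha$. Its leading term will be read off from the two orders of vanishing in Lemma~\ref{lem:surface}.

\subsection{An Abelian Variety of Dimension Ten}
Let $\zeta$ act on the Jacobian $J$ of $C_0$ through $x\mapsto\zeta x$. Its eigenvalues on the tangent space are $\zeta$ and $\zeta^2$. Since $\Oo$ is a principal ideal domain, $J=\CC^2/\Oo$, where $\Oo$ is embedded by $a\mapsto(a,\sigma(a))$. The polarization is invariant under $\zeta$, so its alternating form is $(a,b)\mapsto\ell(a\bar b)$, where
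\[
\ell(a)=\im\big(\lambda a+\lambda'\sigma(a)\big)
\]
for some real numbers $\lambda,\lambda'>0$.

Write $L=L_4$ and put $\Omega(x,y)=\ell(\la x,y\ra)$. This alternating form is $\U(L)$-invariant, and it is unimodular on $L$ because $\eps$ is a unit. We have
\[
L\otimes_\ZZ\RR=V\oplus V'\,,\qquad V=L\otimes_\Oo\CC\,,\quad V'=L\otimes_{\Oo,\sigma}\CC\,,
\]
where $V$ has signature $(4,1)$ and $V'$ is positive definite. The group $\U(V)\times\U(V')$ preserves $\Omega$, and it contains $\U(L)$ through $\gamma\mapsto(\gamma,\gamma^\sigma)$.

Let $V_-=\CC e_0\subset V$ and $V_+=V_-^\perp$. Reversing the complex structure on $V_-$, we get a complex vector space
\[
T=\overline{V_-}\oplus V_+\oplus V'
\]
on which $\Omega$ is the imaginary part of a positive definite Hermitian form. So $T/L$ is a principally polarized abelian variety. Let $s$ be its $\zeta$-invariant characteristic and $\vartheta$ the associated theta function. Since $s$ is unique and $\U(L)$ commutes with $\zeta$, the whole group $\U(L)$ preserves $s$.

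Let $u_0,\dots,u_4$ be the complex linear coordinates on $\overline{V_-}\oplus V_+$ dual to $e_0,\dots,e_4$.

\begin{lemma}\label{lem:leading}
The restriction of $\vartheta$ to $\overline{V_-}\oplus V_+$ is the product of $u_0^3u_1u_2u_3u_4$ with a holomorphic function which is nonzero at the origin.
\end{lemma}

\begin{proof}
The splitting $L=\bigoplus\Oo e_j$ decomposes $T/L$ into five principally polarized surfaces, and $\vartheta$ is the product of the theta functions of their $\zeta$-invariant characteristics. We apply Lemma~\ref{lem:surface} to each factor.

For $j\geq1$, the element $\zeta$ acts by $\zeta$ on the $u_j$-axis and by $\zeta^2$ on the complementary line in $V'$. So $\eta=\zeta$, and the $u_j$-axis is $T_1$. For $j=0$, it acts by $\bar\zeta=\zeta^4$ on the $u_0$-axis and by $\zeta^2$ on the complementary line. So $\eta=\zeta^2$, and the $u_0$-axis is $T_3$.
\end{proof}

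\subsection{The Gradient of the Theta Function}

\begin{prop}\label{prop:form}
There are a holomorphic one-form $\alpha$ on $\Hc4$ and a character $\psi$ of $\U(L)$ such that:
\begin{enumerate}
\item $\gamma^*\alpha=\psi(\gamma)\alpha$ and $\psi(\gamma)^8=(\det\gamma)^8$ for all $\gamma\in\U(L)$;
\item $\alpha=d(z_1z_2z_3z_4)+$ terms of higher order.
\end{enumerate}
In particular $\psi$ is a character of $\Gamma_4$ of finite order. It satisfies $\psi(r_j)=e^{2\pi i/10}$, and it is trivial on the permutations of $e_1,\dots,e_4$.
\end{prop}

\begin{proof}
Let $K=\U(V_-)\times\U(V_+)$ be the stabilizer in $\U(V)$ of $0\in\Hc4$. For $k=(k_-,k_+)\in K$ and $g'\in\U(V')$,
\begin{equation}\label{eq:det}
{\det}_T(k,g')=k_-^{-2}\det k\,\det g'\,.
\end{equation}
Hence the metaplectic cover restricts to the double cover of $\U(V)\times\U(V')$ defined by the square root of $\det g\det g'$, and
\[
\varpi_0(g,g')=(\det g\,\det g')^{-1/2}\,\varpi(g,g')
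\]
is a representation of $\U(V)\times\U(V')$ itself.

Let $\mathfrak p^+=\Hom(V_-,V_+)\subset\mathfrak u(V)_\CC$ be the holomorphic tangent space of $\Hc4$ at $0$, and $\mathfrak p^-$ its conjugate. Inside $\mathfrak{sp}(T,\Omega)_\CC$ we have $\mathfrak p^+=\overline{V_-}\otimes V_+\subset\Sym^2T$ and $\mathfrak p^-\subset\Sym^2T^*$.

Now consider the subspace $V_+\subset\Sym^1T$ of the representation space. By (W1) and (\ref{eq:det}), $\varpi_0(k,g')$ acts on it by $k_-^{-1}k_+$. So this subspace is fixed by $\U(V')$, and we may identify it with $\mathfrak p^+$ as a $K$-module, with $e_j$ corresponding to $\partial/\partial z_j$. The formula
\begin{equation}\label{eq:alpha}
(g^*\alpha)_0(v)=\Theta\big(\varpi_0(g,1)v\big)\,,\qquad g\in\U(V),\ v\in V_+\,,
\end{equation}
therefore defines a smooth $(1,0)$-form $\alpha$ on $\Hc4$. It is holomorphic, because $\mathfrak p^-$ lowers degrees by two and so annihilates $V_+$.

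Let $\gamma\in\U(L)$. Since $\U(V')$ fixes $v$,
\[
\varpi_0(\gamma g,1)v=\varpi_0(\gamma,\gamma^\sigma)\varpi_0(g,1)v\,.
\]
As $\gamma$ preserves $L$ and $s$, (W2) gives $\gamma^*\alpha=\psi(\gamma)\alpha$ for a character $\psi$ with $\psi(\gamma)^8=(\delta\,\sigma(\delta))^{-4}$, where $\delta=\det\gamma$. For $\delta\in\mu_{10}$ this number is $\delta^{-12}=\delta^8$, which proves (1).

To prove (2) we differentiate (\ref{eq:alpha}) at $g=1$. On the left, $\mathfrak p^+$ acts on holomorphic forms by differentiation along the constant vector fields $\partial/\partial z_j$. On the right, $\partial/\partial z_j$ acts as multiplication by $c\,e_0e_j$, with $c\neq0$ independent of $j$. Writing $\alpha=\sum\alpha_j\,dz_j$, we obtain for every multi-index $m=(m_1,\dots,m_4)$
\[
\frac{\partial^{|m|}\alpha_j}{\partial z^m}(0)
=c^{|m|}\Big(\partial_{u_0}^{|m|}\,\partial_{u_1}^{m_1}\cdots\partial_{u_4}^{m_4}\,\partial_{u_j}\vartheta\Big)(0)\,.
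\]
By Lemma~\ref{lem:leading}, for $|m|\leq3$ this vanishes unless $z^mz_j=z_1z_2z_3z_4$. In that case it is a nonzero number independent of $j$. This gives (2), after rescaling $\alpha$.

Since $\alpha\neq0$, the character $\psi$ is trivial on scalars. Its values on the $r_j$ and on the permutations are given by their action on the leading term.
\end{proof}

\section{The Mirror Divisor}

We now compute the self-intersection of $\Dd_4$. We first descend from $\alpha$ to modular forms in dimensions three, two and one by taking normal derivatives, as in the quasi-pullback of Borcherds products \cite{BKPS}. We then determine their divisors in the opposite order.

\subsection{Three Modular Forms}
Every mirror is fixed pointwise by a conjugate of $r_4$, and $\psi(r_4)\neq1$. So $\alpha$ pulls back to zero on every mirror. Along $M_4$ it is thus a section of the conormal bundle $\Ll$, that is, a modular form $\chi_3$ of weight one on $\Hc3$. Its leading term is $z_1z_2z_3$, up to a nonzero constant.

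Suppose that $\chi_p$ is a modular form of weight $4-p$ on $\Hc p$ with leading term $z_1\cdots z_p$. Then $r_p$ multiplies $\chi_p$ by $e^{2\pi i/10}$, so $\chi_p$ vanishes along $M_p$. By the shape of the leading term, the order of vanishing is one. For $p\geq2$, the normal derivative $\chi_{p-1}$ of $\chi_p$ along $M_p$ is a modular form of weight $5-p$ on $\Hc{p-1}$, with leading term $z_1\cdots z_{p-1}$.

This defines $\chi_3$, $\chi_2$ and $\chi_1$. We have
\[
\Div\chi_p=\Dd_p+R_p\,,
\]
where $R_p$ is an effective $\Gamma_p$-invariant divisor containing no mirror. Moreover, for $p=2,3$,
\begin{equation}\label{eq:restr}
\Div\chi_{p-1}=(\Dd_p-M_p)|_{M_p}+R_p|_{M_p}\,.
\end{equation}

\begin{prop}\label{prop:div}
For $p=1,2,3$ we have $\Div\chi_p=\Dd_p$.
\end{prop}

\begin{proof}
Let first $p=1$, and give $\Hc1$ the metric $d$ of curvature $-1$. Using $\eps^2=\eps+1$, one checks that
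\[
\iota(e_0)=-\eps e_0-\eps e_1\,,\qquad\iota(e_1)=e_0+\eps e_1
\]
defines an element $\iota\in\U(L_1)$ of trace zero. So $\iota$ is a half-turn about some point $m\in\Hc1$, and
\[
\cosh d(0,m)=\cosh\frac{d(0,\iota0)}2=\frac{|\la\iota e_0,e_0\ra|}{|\la e_0,e_0\ra|}=\eps=\frac{\cos(\pi/3)}{\sin(\pi/10)}\,.
\]
Thus $0$ and $m$ are the vertices of angles $\pi/10$ and $\pi/2$ of a triangle whose third angle is $\pi/3$. It follows that $r_1$ and $\iota$ generate a triangle group $\Delta(2,3,10)<\Gamma_1$.

On the quotient orbifold of this group, the degree of $\Ll^3$ is
\[
\frac32\Big(1-\frac12-\frac13-\frac1{10}\Big)=\frac1{10}\,.
\]
The zero of $\chi_1$ at the origin already contributes $1/10$. So $\chi_1$ has no zero outside the orbit of the origin, and $R_1=0$.

Let now $p\in\{2,3\}$ and assume that $R_{p-1}=0$. Comparing (\ref{eq:restr}) with (\ref{eq:incl}), we see that $R_p$ does not meet $M_p$. By invariance, it does not meet $\Dd_p$. In a compact manifold quotient, $\Dd_p+R_p$ descends to an ample divisor, which is connected because $p\geq2$. Hence $R_p=0$.
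\end{proof}

\subsection{Dimension Four}

\begin{prop}\label{prop:trivial}
Let $\Gamma<\Gamma_4$ be torsionfree of finite index, and let $D$ be the image of $\Dd_4$ in $Y=\Gamma\backslash\Hc4$. Then $\Oo_Y(D)$ is numerically trivial on every irreducible component of $D$.
\end{prop}

\begin{proof}
At a point where two mirrors meet, $\alpha$ is conormal to both and therefore vanishes. So $(\Dd_4-M_4)|_{M_4}$ is supported on $\Div\chi_3=\Dd_3$. It is reduced by Lemma~\ref{lem:mirrors}, so by (\ref{eq:incl}) it is equal to $\Dd_3$. The normal bundle of $M_4$ is $\Ll^{-1}$, and thus
\[
\Oo_{\Hc4}(\Dd_4)|_{M_4}\cong\Ll^{-1}\otimes\Oo_{\Hc3}(\Dd_3)\,.
\]
The form $\chi_3$ trivializes the right hand side, equivariantly under a subgroup of finite index of the stabilizer of $M_4$. The same then holds for every mirror. Hence $\Oo_Y(D)$ becomes trivial on a finite cover of the normalization of each component of $D$.
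\end{proof}

\section{Proof of Theorems~\ref{thm:main} and~\ref{thm:map}}\label{sec:proof}

We first construct a homomorphism onto some cocompact Fuchsian group, which already shows that $\Gamma_4$ is large. We then determine this group.

\subsection{The Fibration}
Fix a torsionfree normal subgroup $\Gamma$ of finite index in $\Gamma_4$, contained in $\ker\psi$. Let $Y$ and $D$ be as in Proposition~\ref{prop:trivial}. The finite group $G=\Gamma_4/\Gamma$ acts on the projective manifold $Y$, and $\alpha$ descends to $Y$.

\begin{prop}\label{prop:fibration}
There is a surjective holomorphic map $f:Y\to C$ with connected fibers onto a smooth curve of genus at least two, such that:
\begin{enumerate}
\item $G$ acts on $C$, and $f$ is equivariant;
\item $\alpha$ is the pullback of a holomorphic one-form on $C$;
\item every connected component of $D$ is the support of a fiber of $f$.
\end{enumerate}
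\end{prop}

\begin{proof}
Consider in $\mathrm H^1(Y,\CC)$ the sum of the eigenspaces of $G$ for the Galois conjugates of $\psi$. It is the complexification of a $G$-invariant rational Hodge substructure $E\subset\mathrm H^1(Y,\QQ)$. These eigenspaces all have the same dimension, which is positive because of $\alpha$. There are at least four of them, since the order of $\psi$ is divisible by ten. So $\dim E\geq4$.

Let $A$ be a quotient of the Albanese variety of $Y$ with $\mathrm H^1(A,\QQ)=E$, and let $a:Y\to A$ be the induced map. Then $\dim A\geq2$, and $a(Y)$ generates $A$.

No Galois conjugate of $\psi$ is trivial on $r_4$. As we saw for $\alpha$, this implies that every holomorphic one-form in $E\otimes\CC$ pulls back to zero on every mirror. Therefore $a$ maps each connected component of $D$ to a point.

Let $S\subset Y$ be the intersection of two general very ample divisors. By Proposition~\ref{prop:trivial}, each connected component $D'$ of $D$ cuts out on $S$ a nonzero effective divisor with
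\begin{equation}\label{eq:square}
(D'|_S)^2=D\cdot D'\cdot S=0\,.
\end{equation}
Suppose that $\dim a(Y)\geq2$. Then $a|_S$ is generically finite. The pullback to $S$ of an ample class on $A$ has positive square, and it is orthogonal to $D'|_S$. By the Hodge index theorem $(D'|_S)^2<0$, contradicting (\ref{eq:square}).

Hence $a(Y)$ is a curve. Let $Y\xrightarrow{f}C\to A$ be the Stein factorization of $a$. The Jacobian of $C$ surjects onto $A$, so $C$ has genus at least two. Assertion (1) holds because $E$ is $G$-invariant, and (2) because $\alpha\in E\otimes\CC$.

The general fiber of $f|_S$ is a complete intersection curve in a connected threefold, so all fibers of $f|_S$ are connected. By Zariski's lemma \cite[III.8.2]{BHPV}, a nonzero divisor of square zero supported in a connected fiber is a rational multiple of that fiber. We apply this to $D'|_S$. Every component of the fiber of $f$ containing $D'$ is a divisor, and these components meet the general surface $S$ in curves with no common component. So they all belong to $D'$, which proves (3).
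\end{proof}

Identify the universal cover of $C$ with $\Hc1$, and lift $f$ to a holomorphic map $F:\Hc4\to\Hc1$. By (1), for each $\gamma\in\Gamma_4$ there is a unique $\rho(\gamma)\in\PU(1,1)$ with
\[
F\circ\gamma=\rho(\gamma)\circ F\,.
\]
Since $f$ has connected fibers, $\rho(\Gamma)=\pi_1(C)$. Hence $F$ is surjective, and $\Delta=\rho(\Gamma_4)$ is a cocompact Fuchsian group.

By (2) we have $\alpha=F^*\beta$ for a holomorphic one-form $\beta$ on $\Hc1$, and
\begin{equation}\label{eq:beta}
\rho(\gamma)^*\beta=\psi(\gamma)\beta\,.
\end{equation}
Put $\xi=F(0)$. By (3),
\begin{equation}\label{eq:fiber}
F(M_4)=\{\xi\}\qquad\text{and}\qquad F^{-1}(\Delta\xi)=\Dd_4\,.
\end{equation}

\subsection{Two Elliptic Points}

\begin{lemma}\label{lem:points}
The order of the stabilizer of $\xi$ in $\Delta$ is divisible by ten. There is a point $\xi'\notin\Delta\xi$ whose stabilizer has order divisible by five, and such that $\cosh d(\xi,\xi')<5$.
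\end{lemma}

\begin{proof}
Since $\chi_3\neq0$, the form $\alpha=F^*\beta$ is nonzero at some point of $M_4$. So $\beta(\xi)\neq0$. By (\ref{eq:beta}), if $\gamma$ fixes $0$ then $\rho(\gamma)$ is the rotation about $\xi$ with multiplier $\psi(\gamma)$. Thus $\rho(r_4)$ has order ten, and $\rho$ is trivial on the permutations of $e_1,\dots,e_4$.

Consider the vector
\[
v=\eps^3e_0+\eps^2(e_1+e_2+e_3+e_4)\,,\qquad\la v,v\ra=-\eps^7+4\eps^4=-\eps\,.
\]
Let $q\in\Hc4$ be the corresponding point, and put $\xi'=F(q)$. As $\la v,v\ra$ is a unit, $L=\Oo v\oplus v^\perp$. So the map $\gamma_v$ which multiplies $v$ by $\zeta$ and is the identity on $v^\perp$ belongs to $\U(L)$. It has order five and fixes $q$, and $\psi(\gamma_v)^8=\zeta^8\neq1$. By (\ref{eq:beta}), $\rho(\gamma_v)$ is a rotation of order five about $\xi'$.

Next, the four vectors
\[
\eps^{-1}e_0+\eps e_1\,,\qquad e_2-e_1\,,\qquad e_3-e_2\,,\qquad e_4-e_3
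\]
are orthogonal to $v$ and have norm two. The products of consecutive ones are $-\eps,-1,-1$, and the other products vanish. So the reflections $x\mapsto x-\la x,w\ra w$ in these vectors $w$ generate a Coxeter group $W<\U(L)$ of type $H_4$. It has order $14400$, fixes $v$, and acts faithfully and irreducibly on $v^\perp\otimes_\Oo\CC$. Its four generators are conjugate, and three of them are transpositions. Hence $\rho(W)=1$. Thus $F$ is $W$-invariant, and by irreducibility
\begin{equation}\label{eq:critical}
dF_q=0\,.
\end{equation}

Suppose that $q$ lies on a mirror. The mirrors through $q$ are pairwise orthogonal and are permuted by $W$, so by irreducibility there are four of them. Then $W$ embeds into $\mu_{10}^4\rtimes S_4$. This is impossible, because $9$ divides $14400$ but not $10^4\cdot24$. So $q\notin\Dd_4$, and $\xi'\notin\Delta\xi$ by (\ref{eq:fiber}).

Finally, choose ball coordinates on $\Hc4$ centered at $q$, and a disc coordinate on $\Hc1$ centered at $\xi'$. The Euclidean norm $t$ of the point of $M_4$ nearest to $q$ satisfies
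\[
\frac{t^2}{1-t^2}=\frac{|\la v,e_4\ra|^2}{|\la v,v\ra|}=\eps^3\,,
\]
that is, $t^2=\eps/2$. This point is mapped to $\xi$. By (\ref{eq:critical}) and the Schwarz lemma, $|F(z)|\leq\|z\|^2$ in these coordinates. So $|\xi|\leq\eps/2$, and
\[
\cosh d(\xi,\xi')=\frac{1+|\xi|^2}{1-|\xi|^2}\leq\frac{4+\eps^2}{4-\eps^2}<5\,.\qedhere
\]
\end{proof}

\subsection{The Triangle Group}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:map}]
We first show that $\Delta$ is a triangle group. By Lemma~\ref{lem:points},
\[
\sin\frac\pi{10}\,\sin\frac\pi5\,\cosh d(\xi,\xi')-\cos\frac\pi{10}\,\cos\frac\pi5<1\,.
\]
So there is a compact triangle with side $[\xi,\xi']$ and with angles $\pi/10$ at $\xi$ and $\pi/5$ at $\xi'$. The rotations by $2\pi/10$ about $\xi$ and by $2\pi/5$ about $\xi'$ belong to $\Delta$. Their product, in a suitable order, fixes the third vertex, and so has finite order.

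The nonelementary subgroup $\Delta'<\Delta$ generated by these two rotations therefore has Serre's property FA \cite[\S~I.6]{Ser}. A finitely generated nonelementary Fuchsian group with property FA is a cocompact triangle group, since all the others split nontrivially over a cyclic subgroup. So $\Delta'$ is cocompact, and has finite index in $\Delta$. Then $\Delta$ has property FA as well, and it is a triangle group.

The points $\xi$ and $\xi'$ are inequivalent elliptic points. So the signature of $\Delta$ is $(n,5k,10l)$ with $n\geq2$ and $k,l\geq1$, where $\xi$ has order $10l$ and $\xi'$ has order $5k$. The map which folds $\Hc1$ onto the fundamental triangle of the associated reflection group does not increase distances. Hence $d(\xi,\xi')$ is at least the length of the corresponding side of that triangle, and
\[
\frac{\cos\frac\pi n+\cos\frac\pi{5k}\cos\frac\pi{10l}}{\sin\frac\pi{5k}\sin\frac\pi{10l}}\leq\cosh d(\xi,\xi')<5\,.
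\]
The left hand side is increasing in each of $n,k,l$. For $(n,k,l)=(3,1,1)$, $(2,2,1)$ and $(2,1,2)$ it exceeds $6.9$, $9.4$ and $8.6$ respectively. So $(n,k,l)=(2,1,1)$, and $\Delta=\Delta(2,5,10)$. The description of $\Dd_4$ in Theorem~\ref{thm:map} is now (\ref{eq:fiber}).

The abelianization of $\Delta$ is $\ZZ/10$, and the three vertex groups inject into it. Thus $[\Delta,\Delta]$ is torsionfree, with Euler characteristic
\[
10\Big(\frac12+\frac15+\frac1{10}-1\Big)=-2\,.
\]
The curve $[\Delta,\Delta]\backslash\Hc1$ has genus two and an automorphism of order five, so it is $C_0$. The remaining assertions of both theorems follow with $\Gamma^0=\rho^{-1}([\Delta,\Delta])$, since $\pi_1(C_0)$ surjects onto the free group of rank two.
\end{proof}

\section{Proof of Corollaries~\ref{cor:super},~\ref{cor:product} and~\ref{cor:toledo}}\label{sec:cor}

\begin{proof}[Proof of Corollary~\ref{cor:super}]
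Choose a finitely generated, unbounded, Zariski dense subgroup of $\mathbf H(k)$. Like every finitely generated group, it is a quotient of a finite index subgroup of $\pi_1(C_0)$. Compose this quotient map with $\rho$.

The kernel of $\rho$ is infinite, because $\rho$ sends the infinite stabilizer of $M_4$ into the finite stabilizer of $\xi$. Since $\PU(4,1)$ is simple, a nontrivial homomorphism with nontrivial kernel cannot extend to it.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:product}]
(1) Let $\Sigma$ be a finite subset of the commensurator of $\Gamma_4$. Let $Z_\Sigma$ be the set of unit tangent vectors of $\Hc4$ annihilated by $d(F\circ g)$ for all $g\in\Gamma_4\Sigma\Gamma_4$. This set is closed and $\Gamma_4$-invariant.

The group $\PU(4,1)$ is transitive on unit tangent vectors, the commensurator is dense in it, and $F$ is not constant. So the intersection of all the sets $Z_\Sigma$ is empty. By cocompactness, $Z_\Sigma$ is empty for some $\Sigma$.

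Write $\Gamma_4\Sigma\Gamma_4=\bigcup_{j=1}^N\Gamma_4g_j$. Then $(F\circ g_1,\dots,F\circ g_N)$ is an immersion. It descends to a map $\Gamma\backslash\Hc4\to C_0^N$ for every torsionfree subgroup $\Gamma$ of finite index in $\Gamma_4\cap\bigcap_jg_j^{-1}\Gamma^0g_j$.

(2) Let $h$ be the Hermitian form defining the lattice. After scaling $h$ and applying a field automorphism, we may assume that $h$ has signature $(p,1)$ and that $h^\sigma$ is positive definite. The number $\delta=-\eps/\det h$ is then totally positive.

By Landherr's theorem, Hermitian forms over $\QQ(\zeta)$ are classified by their rank, their signatures, and their determinant modulo norms \cite[Ch.~10]{Sch}. So $L\otimes\QQ$ is isometric to $\delta h$ if $p=4$, and to $h\oplus\la1,\dots,1,\delta\ra$ if $p\leq3$. Hence a finite manifold cover $X$ of the quotient of $\Hc p$ by our lattice immerses holomorphically into the manifold of (1). It follows that $X$ has a nonconstant holomorphic map to $C_0$. The image of $\pi_1(X)$ has finite index in $\pi_1(C_0)$, so the lattice is large.

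For $p=3$ the rank of $h$ is even, so the class of $\det h$ modulo norms is unchanged by scaling. Up to field automorphisms, it is therefore an invariant of the commensurability class of the lattice. It takes infinitely many values, because infinitely many primes of $\QQ(\sqrt5)$ are inert in $\QQ(\zeta)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:toledo}]
The pullback by $\rho$ of the K\"ahler class of $\PU(1,1)$ is represented by $F^*\omega_1$. This form is nonnegative, not identically zero, and of complex rank at most one. By the Schwarz lemma, $F^*\omega_1\leq\omega_4$. Hence
\[
0\leq F^*\omega_1\wedge\omega_4^3\leq\tfrac14\,\omega_4^4\,,
\]
and $0<i_\rho\leq1/4$.

Composition with the surjection $\rho:\Gamma^0\to\pi_1(C_0)$ is an embedding of representation spaces, and it is injective on conjugacy classes. For $\tau:\pi_1(C_0)\to G'$ we have $\tau^*\kappa'=i_\tau[\omega_1]$ in $\mathrm H^2(C_0,\RR)$. So $i_{\tau\circ\rho}=i_\tau\,i_\rho$. The last assertion follows by letting $\tau$ range over the Teichm\"uller space of genus two.
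\end{proof}

\end{document}
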